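# A 3-adic lower bound for multicolor Ramsey numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r(t;\ell)$ be the $\ell$-color Ramsey number of $K_t$. We prove that $r(t;3m)>(3^m/t)^{t-2}$ for all $t\ge3$ and $m\ge1$. Hence $r(t;\ell)\ge 2^{(0.5283\ldots-o(1))\ell t}$ when $t\to\infty$ and $\ell/\log t\to\infty$. The best previous constant was $1/2$, from work of Bradač. The improvement is exponential in $\ell t$ once $\ell\ge 36\log_2 t$ and $t$ is large. For fewer colors, including every fixed $\ell\ge3$, we improve Bradač's stated bound by a factor of order $t$.

## 1. Introduction

The Ramsey number $r(t;\ell)$ is the least $n$ such that every $\ell$-coloring of the edges of $K_n$ contains a monochromatic $K_t$. All logarithms are to base $2$.

### Previous results

Conlon and Ferber [5] proved that $r(t;q+1)>2^{t/2}q^{3t/8+o(t)}$ for every prime $q$. Their bounds were improved by Wigderson [10], by Sawin [9], and then independently by Campos and Pohoata [4] and by Attwa, López Vidal and Morris [2]. The best bound we know of is due to Bradač [3]: for every fixed $\ell\ge3$,
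$$r(t;\ell)=\Omega\big(2^{(\ell-1)t/2}\big).\tag{1}$$

Through the product inequality $r(t;\ell_1+\ell_2)-1\ge (r(t;\ell_1)-1)(r(t;\ell_2)-1)$ of Abbott [1], each of these results gives $r(t;\ell)\ge2^{(\gamma-o(1))\ell t}$ as $t,\ell\to\infty$, with the following constants.

| Source | $\gamma$ |
|---|---|
| Conlon–Ferber | $7/24=0.2916\ldots$ |
| Wigderson | $3/8$ |
| Sawin | $0.3837\ldots$ |
| Campos–Pohoata; Attwa–López Vidal–Morris | slightly larger, below $0.4$ |
| Bradač | $1/2$ |
| **This paper, when $\ell/\log t\to\infty$** | $\frac13\log 3=0.5283\ldots$ |

The value $1/2$ is a natural barrier for the method used since [10]. That method overlays independent random blow-ups of a $K_t$-free graph in which $t$ random vertices span no edge with probability about $2^{-\gamma t^2}$. Sampling vertices from a single such graph already gives $r(t;2)\ge 2^{(\gamma-o(1))t}$. So the method cannot pass $\gamma=1/2$ without exponentially improving Erdős's two-color bound.

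In a different regime, OpenAI [8] proved that $r(3;\ell)=\ell^{\Theta(\ell)}$. Lexicographic powers of triangle-free colorings then give $K_t$-free colorings on $2^{\Theta(\ell\log\ell\log t)}$ vertices. This is only $2^{o(\ell t)}$ when $\log \ell=o(t/\log t)$.

### New results

**Theorem 1.** *For all integers $t\ge3$ and $\ell\ge3$,*
$$r(t;\ell)>\left(\frac{3^{\lfloor \ell/3\rfloor}}{t-1}\right)^{t-2}.$$

**Corollary 2.**

(a) *If $t\to\infty$ and $\ell/\log t\to\infty$, then $r(t;\ell)\ge 3^{(1/3-o(1))\ell t}$.*

(b) *If $t$ is sufficiently large and $\ell\ge36\log t$, then $r(t;\ell)>2^{0.5005\,\ell t}$.*

(c) *If $t\ge1000$ and $\ell\ge50\log t$, then $r(t;\ell)>2^{0.505\,\ell t}$.*

Thus Theorem 1 improves the bounds above by a factor $2^{\Omega(\ell t)}$ throughout the range $36\log t\le \ell\le 2^{o(t/\log t)}$. For fewer colors we have a much smaller gain.

**Theorem 3.** *As $t\to\infty$, uniformly for $3\le\ell\le\sqrt t$,*
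$$r(t;\ell)\ge(1-o(1))\,\frac te\,2^{(\ell-1)t/2}.$$

Theorem 1 is the main contribution, and its exponential improvement needs the number of colors to grow at least logarithmically with $t$. For fixed $\ell$ we do not improve the base of the exponential in (1). There Theorem 3 gains a factor of order $t$, by a careful count in Bradač's construction followed by vertex deletion.

### The idea and its sources

Consider a low-rank matrix $F$ over $\mathbb F_3$ with zero diagonal, indexed by an ordered set. Color a pair $u<v$ according to whether

- $F(u,v)=1$,
- $F(u,v)=2$, or
- $F(u,v)=0$ and $F(v,u)\ne0$.

The rank bounds the size of a clique in each color. Coloring by the value of an inner product comes from Conlon and Ferber [5]. The ordered, triangular rank argument comes from Bradač [3]. The third color corresponds to the digraph $D^*$ of [3], a step which Bradač credits to an OpenAI model.

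These three colors cover eight of the nine values of $(F(u,v),F(v,u))$. Three colors of the binary construction behind (1) cover only seven values out of eight.

To exploit this gain, we lift $F$ to the $3$-adic integers and reuse the three rules, with fresh colors, at each $3$-adic digit. We choose $F$ so that $F(u,v)+F(v,u)$ is a squared Euclidean distance. A positive integer less than $3^m$ is not divisible by $3^m$, so every pair is colored within $m$ digits, and no random colors are needed. Using congruences of distances to bound the size of a point set goes back to Graham, Rothschild and Straus [7]; see also Frankl and Wilson [6].

## 2. The coloring

For a prime $q$, write $\mathbb Z_q$ for the ring of $q$-adic integers, $\mathbb Q_q$ for its field of fractions, and $\nu$ for the $q$-adic valuation, with $\nu(0)=\infty$. The dot denotes the standard bilinear form.

**Lemma 4.** *Let $q$ be a prime and let $d,m\ge1$. Let $X$ be a finite set with maps $a,b:X\to\mathbb Z_q^d$ such that*
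$$\big(a(u)-a(v)\big)\cdot\big(b(u)-b(v)\big)\not\equiv0\pmod{q^m}\qquad\text{for all distinct }u,v\in X.\tag{2}$$
*Then $r(d+2;qm)>|X|$.*

*Proof.* Define
$$F(u,v)=a(u)\cdot\big(b(u)-b(v)\big)\in\mathbb Z_q .$$
Then $F(u,u)=0$, and $F(u,v)+F(v,u)$ equals the left-hand side of (2). So for distinct $u,v$, at least one of $F(u,v)$ and $F(v,u)$ is not divisible by $q^m$.

Fix a linear order on $X$. Give the pair $u<v$ the color $(c,s)$, where
$$c=\min\{\nu(F(u,v)),\ \nu(F(v,u))\}\in\{0,\dots,m-1\}$$
and $s\in\{0,\dots,q-1\}$ is the residue of $q^{-c}F(u,v)$ modulo $q$. This uses at most $qm$ colors.

Suppose that $u_1<\dots<u_k$, with $k\ge2$, form a clique of color $(c,s)$. We must show that $k\le d+1$. Let $A$ be the $k\times k$ matrix with entries
$$A_{ij}=q^{-c}F(u_i,u_j).$$
By the definition of the coloring:

1. every entry of $A$, on either side of the diagonal, lies in $\mathbb Z_q$, and $A_{ii}=0$;
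2. $A_{ij}\equiv s\pmod q$ whenever $i<j$;
3. if $s=0$, then $A_{ij}\not\equiv0\pmod q$ whenever $i>j$.

The last property holds because the minimum defining $c$ is attained in at least one of the two directions.

Let $W\subseteq\mathbb Q_q^k$ be spanned by the all-ones vector $\mathbf 1$ and the $d$ vectors
$$\big(b(u_1)_h,\dots,b(u_k)_h\big),\qquad 1\le h\le d.$$
Then $\dim W\le d+1$. Since
$$A_{ij}=q^{-c}\,a(u_i)\cdot b(u_i)-\sum_{h=1}^d q^{-c}a(u_i)_h\,b(u_j)_h,$$
every row $A_i$ of $A$ lies in $W$. We now construct a $k\times k$ matrix $B$ over $\mathbb Z_q$, with rows in $W$, whose reduction modulo $q$ is lower triangular with nonzero diagonal.

*Case $s\ne0$.* Let the rows of $B$ be $A_1-s\mathbf 1,\dots,A_k-s\mathbf 1$. By properties 1 and 2, the entries above the diagonal vanish modulo $q$, and each diagonal entry is $-s$.

*Case $s=0$.* Let the rows of $B$ be $A_2,A_3,\dots,A_k,\mathbf 1$, in this order. For $i<k$ we have $B_{ij}=A_{i+1,j}$. This vanishes modulo $q$ for $j>i$ by properties 1 and 2, and is nonzero modulo $q$ for $j=i$ by property 3. Finally, $B_{kk}=1$.

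In both cases $\det B\not\equiv0\pmod q$, so the $k$ rows of $B$ are linearly independent over $\mathbb Q_q$. They lie in $W$, and therefore $k\le d+1$. ∎

## 3. Proof of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Put $d=t-2$ and $m=\lfloor\ell/3\rfloor$. The polynomial $z^2+2$ has the simple root $1$ modulo $3$. By Hensel's lemma, there is $\theta\in\mathbb Z_3$ with $\theta^2=-2$.

Consider the Euclidean lattice
$$\Lambda=\{(x,\sqrt2\,y):x,y\in\mathbb Z^d\}\subset\mathbb R^{2d},$$
which has covolume $2^{d/2}$. For $u=(x,\sqrt2\,y)\in\Lambda$, define vectors in $\mathbb Z_3^d$ by
$$a(u)=x+\theta y,\qquad b(u)=x-\theta y.$$
If $v=(x',\sqrt2\,y')\in\Lambda$, then
$$\big(a(u)-a(v)\big)\cdot\big(b(u)-b(v)\big)=\|x-x'\|^2+2\|y-y'\|^2=\|u-v\|^2.\tag{3}$$

An open ball of radius $3^{m/2}/2$ in $\mathbb R^{2d}$ has volume $\pi^d(3^m/4)^d/d!$. Averaging its center over a fundamental domain of $\Lambda$, we find such a ball whose set $X$ of lattice points satisfies
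$$|X|\ \ge\ \frac1{d!}\left(\frac{\pi\,3^m}{4\sqrt2}\right)^d\ \ge\ \frac{1}{d!}\left(\frac{3^m}{2}\right)^d\ \ge\ \left(\frac{3^m}{d+1}\right)^d.$$
Here we used $\pi>2\sqrt2$ and the AM–GM bound $d!\le((d+1)/2)^d$.

For distinct $u,v\in X$, the quantity (3) is an integer strictly between $0$ and $3^m$. Hence (2) holds with $q=3$, and Lemma 4 gives
$$r(t;\ell)\ge r(d+2;3m)>|X|\ge\left(\frac{3^m}{t-1}\right)^{t-2}.\qquad∎$$

*Proof of Corollary 2.* Let $\alpha=\frac13\log3=0.52832\ldots$. Since $\lfloor\ell/3\rfloor\ge(\ell-2)/3$, Theorem 1 gives
$$\frac{\log r(t;\ell)}{\ell t}>\left(1-\frac2t\right)\left(\alpha-\frac{2\alpha}{\ell}-\frac{\log t}{\ell}\right).$$
Part (a) is immediate. Part (b) follows because $\alpha-1/36>0.50054$ and $\ell\to\infty$ with $t$. In part (c) we have $\ell>498$, so the right-hand side exceeds
$$0.998\,(0.52832-0.00213-0.02)>0.505.\qquad∎$$

## 4. Proof of Theorem 3

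We use the binary case of Bradač's construction [3], with independent labels for the different colors as in [9, 10]. Put $d=t-1$ and
$$\Omega=\{(a,b)\in\mathbb F_2^d\times\mathbb F_2^d: a\cdot b=1\}.$$

**Lemma 5.** *If $(a_1,b_1),\dots,(a_t,b_t)$ are independent and uniform in $\Omega$, then*
$$\Pr\big[a_i\cdot b_j=1\text{ for all }i<j\big]\le K\,2^{-\binom t2},\qquad\text{where }K=(t+1)\,2^{(\log t+3/2)^2/2}.$$

*Proof.* Each $a_j$ is uniform among the nonzero vectors. Given $a_j$, the vector $b_j$ is uniform in an affine hyperplane of size $2^{d-1}$.

Let $r_j$ be the rank of $a_1,\dots,a_j$, with $r_0=0$. At most $2^{d-r_j}$ vectors $b$ satisfy $a_i\cdot b=1$ for all $i\le j$. So, given $a_1,\dots,a_t$, the event has probability at most $\prod_{j=1}^t2^{1-r_j}$.

The set $H=\{j:r_j=r_{j-1}\}$ determines all the ranks $r_j$. A uniform nonzero vector lies in a given $r$-dimensional subspace with probability $(2^r-1)/(2^d-1)\le2^{r-d}$. Hence a given set $H$ occurs with probability at most $\prod_{j\in H}2^{r_j-d}$.

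If $|H|=h$, then the ranks $r_j$ with $j\notin H$ are $1,\dots,t-h$. The contribution of $H$ is therefore at most
$$2^{\,t-dh-\binom{t-h+1}2}=2^{-\binom t2+h-\binom h2}.$$
There are at most $t^h$ sets $H$ of size $h$, and
$$t^h\,2^{h-\binom h2}=2^{h(\log t+3/2)-h^2/2}\le2^{(\log t+3/2)^2/2}.$$
Summing over $0\le h\le t$ proves the lemma. ∎

*Proof of Theorem 3.* For each vertex $u\in\{1,\dots,N\}$ and each $c\in\{1,\dots,\ell-2\}$, choose $(a_c(u),b_c(u))\in\Omega$ uniformly and independently. Color the pair $u<v$ with the least $c$ such that $a_c(u)\cdot b_c(v)=0$. If there is no such $c$, color it $\ell-1$ or $\ell$ by an independent fair coin.

If $u_1<\dots<u_k$ form a clique of color $c\le\ell-2$, then the matrix $(a_c(u_i)\cdot b_c(u_j))_{i,j}$ is lower triangular with ones on the diagonal. Its rank is at most $d$, so $k\le t-1$.

Thus only the last two colors can contain a $K_t$. By Lemma 5, a given $t$-set is monochromatic with probability at most
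$$p=2K^{\ell-2}\,2^{-(\ell-1)\binom t2}.$$
Take
$$N=\left\lfloor\frac te\,(ep)^{-1/(t-1)}\right\rfloor=\left\lfloor\frac te\,2^{(\ell-1)t/2}\,\big(2eK^{\ell-2}\big)^{-1/(t-1)}\right\rfloor.$$
The expected number of monochromatic $t$-sets is at most $(eN/t)^tp\le N/t$. Fix an outcome with at most this many, and delete one vertex from each. This gives $r(t;\ell)>(1-1/t)N$.

Finally, $\log K=O(\log^2t)$, so $(2eK^{\ell-2})^{1/(t-1)}\to1$ uniformly for $3\le\ell\le\sqrt t$. ∎

## 5. Remarks

**An explicit version.** In Section 3, the ball may be replaced by the box $0\le x_i<\sqrt{3^m/(2d)}$, $0\le y_i<\sqrt{3^m/(4d)}$. Squared distances are still less than $3^m$, and the box contains at least $(3^m/(\sqrt8\,d))^d$ lattice points. The coloring depends only on $\theta$ modulo $3^m$. So Corollary 2(a) is attained by a fully explicit coloring.

**Why the prime 3.** For any prime $q$, the same argument applies to the integers of an imaginary quadratic field in which $q$ splits. It gives $r(t;qm)>(c_q\,q^m/t)^{t-2}$ for some $c_q>0$. The resulting constant $\gamma=(\log q)/q$ equals $1/2$ at $q=2$ and exceeds $1/2$ only at $q=3$.

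**Lemma 4 needs logarithmically many colors.** This follows from the polynomial argument of Frankl and Wilson [6]. Let $z(u,v)$ be the left-hand side of (2). By Lucas's theorem, the matrix with entries $\binom{z(u,v)-1}{q^m-1}$, for $u,v\in X$, is the identity modulo $q$. Each row is a polynomial of degree less than $q^m$ in the $2d$ coordinates of $a(v),b(v)$ and the quantity $a(v)\cdot b(v)$. Hence
$$|X|\le\binom{2d+q^m}{2d+1}.$$
This is polynomial in $d$ for fixed $q$ and $m$, and is at most $8^d$ whenever $q^m\le d$. Improving the base in (1) for a fixed number of colors therefore needs a further idea.

## References

[1] H. L. Abbott, A note on Ramsey's theorem, *Canad. Math. Bull.* 15 (1972), 9–10.

[2] Y. Attwa, A. López Vidal and P. Morris, A note on multicolour Ramsey numbers and random sphere graphs, arXiv:2602.02155.

[3] D. Bradač, Off-diagonal Ramsey numbers, arXiv:2605.28793.

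[4] M. Campos and C. Pohoata, An update on multicolor Ramsey lower bounds, arXiv:2601.15183.

[5] D. Conlon and A. Ferber, Lower bounds for multicolor Ramsey numbers, *Adv. Math.* 378 (2021), 107528.

[6] P. Frankl and R. M. Wilson, Intersection theorems with geometric consequences, *Combinatorica* 1 (1981), 357–368.

[7] R. L. Graham, B. L. Rothschild and E. G. Straus, Are there $n+2$ points in $E^n$ with odd integral distances?, *Amer. Math. Monthly* 81 (1974), 21–25.

[8] OpenAI, *Ten advances in mathematics and theoretical computer science*, 2026. See also the account in arXiv:2608.02537.

[9] W. Sawin, An improved lower bound for multicolor Ramsey numbers and a problem of Erdős, *J. Combin. Theory Ser. A* 188 (2022), 105579.

[10] Y. Wigderson, An improved lower bound on multicolor Ramsey numbers, *Proc. Amer. Math. Soc.* 149 (2021), 2371–2374.
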